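\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\ve}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}

\begin{document}
\begin{center}
{\LARGE\bf Smoluchowski's equation for coagulating Langevin particles}

\vspace{0.2in}
{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
A system of spheres is considered which are subject to friction and thermal noise and which merge on contact, conserving mass, volume and momentum.
The distance over which a sphere remembers its velocity is comparable with its radius, or much larger.
In the dilute limit, the distribution of positions and masses is shown to converge, at all times, to the unique solution of a coagulation-diffusion equation.
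The kernel is identified as the rate at which a pair of particles sweeps out volume.
This gives a derivation of the free-molecular kernel of aerosol physics, and of a family of transition kernels joining it to Smoluchowski's.
\end{abstract}

\section{Introduction}\label{I}
A particle suspended in a gas looks like a Brownian motion only from a distance.
It has a velocity, which it keeps over a certain persistence length, and for fine aerosol particles this length is comparable with the radius or much larger.
A cloud of such particles spreads by diffusion, but its collisions are not those of Brownian spheres.
It is customary to describe the cloud by Smoluchowski's coagulation-diffusion equation, with the classical kernel replaced by the free-molecular kernel of kinetic theory, or by an interpolation between the two.
The problem addressed here is to derive this description from the motion of the particles.
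We show that a dilute system of Langevin spheres obeys a coagulation-diffusion equation for all time, and we find the kernel for every value in $(0,\infty]$ of the ratio of persistence length to radius.
The earlier derivations known to us take the free motion to be Brownian, so they do not reach these regimes.

Our estimates on the particle system show that its limit points are weak solutions, but say little about large particles.
To get convergence, we use an idea from Norris \cite{N14}: when diffusivity decreases with mass, a suitably weighted heat kernel is subadditive under coagulation.
This leads to a solution with good moments, which then excludes all other solutions.

The particle system and the scaling are described below.
Section \ref{SOL} deals with the limit equation, Section \ref{TWO} with a single pair of particles, and Section \ref{GH} with a priori estimates for the full system.
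Earlier work is reviewed in Section \ref{RW}.
Convergence is proved in Theorem \ref{T1}, which is the main result.
Section \ref{APP} turns to the cases of physical interest.

A particle has a mass $m\in\N=\{1,2,\dots\}$ and a state $\xi=(X,V)\in\R^3\times\R^3$.
It occupies the closed ball with centre $X$ and radius $\ve r_m$, where $r_m=m^{1/3}$.
We are given diffusivities $D_m$, and our standing assumption is
\begin{equation}\label{A}
D_m\text{ is non-increasing},\qquad \inf_m m^{2/3}D_m>0.
\end{equation}
Set $\gamma_m=1/(mD_m)$. A \emph{free particle at scale $\ell$} obeys the Langevin equation
\begin{equation}\label{L}
dX=\ell^{-1}V\,dt,\qquad dV=-\ell^{-2}\gamma_mV\,dt+\ell^{-1}\sqrt{2\gamma_m/m}\,dB,
\end{equation}
where $B$ is a standard Brownian motion in $\R^3$.
Write $M_m$ for the centred Gaussian density with covariance $I/m$.
The measure $\lambda_m=dx\,M_m(v)dv$ is invariant for \eqref{L}, and
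\begin{equation}\label{Y}
Y=X+\ell V/\gamma_m
\end{equation}
is a Brownian motion with generator $D_m\Delta$.

Fix a bounded probability density $\rho$ on $\R^3$.
We start with $N$ particles of mass $1$, whose states are independent with law $\rho(x)M_1(v)dxdv$.
Each particle is labelled by the set $A\subseteq\{1,\dots,N\}$ of initial particles which it contains.
It obeys \eqref{L} with $B=B^A$, where the Brownian motions $B^A$ are independent of each other and of the initial states.
When two balls meet, they are replaced by one particle.
Its mass is the sum of the two masses, and its state is the mass-weighted average of the two states.
If several pairs meet at one instant, or a new ball overlaps another, we merge the first intersecting pair in a fixed ordering of pairs of labels, and repeat until the balls are disjoint.
A particle $\alpha$ thus has a lifetime $[b_\alpha,e_\alpha]$, possibly a single instant.
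Say that $\alpha$ is \emph{present} at time $t$ if $b_\alpha\le t<e_\alpha$, and set
$$
\mu^N_{m,t}=\frac1N\sum_{\alpha\text{ present at }t,\ m_\alpha=m}\delta_{X_\alpha(t)}.
$$

We let $N\to\infty$, with $\ell=\ell_N\le1$ and $\ve=\ve_N$ such that
\begin{equation}\label{SC}
\ell\to0,\qquad N\ve^2=\ell,\qquad \theta_N:=\ve/\ell\to\theta\in[0,\infty).
\end{equation}
The middle condition keeps the collision rate of order one.
The case $\theta=0$ is the \emph{free-molecular regime} and $\theta>0$ is the \emph{transition regime}.
Note that $N\ell=\theta_N^{-2}$ and $N\ve^3=\ell\ve$, and that $\ve N^{1/3}\to0$ and $\ell\ve\log N\to0$.

To define the kernel, take two independent free particles at scale $1$, with masses $j,k$ and stationary velocities $V,V'$.
Set
$$
Z_t=\int_0^t(V'_u-V_u)du,\qquad S_R[s,t]=\bigcup_{s\le u\le t}\bar B(Z_u,R),\qquad
\kappa_{jk}(R)=\lim_{L\to\infty}\frac{\E|S_R[0,L]|}L,
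$$
where $|\cdot|$ denotes volume. The limit exists by subadditivity. Define
\begin{equation}\label{K}
K_\theta(j,k)=
\begin{cases}
\theta^{-2}\kappa_{jk}(\theta(r_j+r_k)),&\theta>0,\\[2pt]
\sqrt{8\pi}\,(r_j+r_k)^2(1/j+1/k)^{1/2},&\theta=0.
\end{cases}
\end{equation}
With $K=K_\theta$, the limit equation is
\begin{equation}\label{CD}
\partial_tf_m=D_m\Delta f_m+Q_m^+(f)-Q_m^-(f),\qquad f_m(0)=\rho1_{m=1},
\end{equation}
where
$$
Q_m^+(f)=\frac12\sum_{j+k=m}K(j,k)f_jf_k,\qquad Q_m^-(f)=f_m\sum_kK(m,k)f_k.
$$
Write $P_t$ for convolution with $p(t,x)=(4\pi t)^{-3/2}e^{-|x|^2/4t}$.
We work on an arbitrary finite interval $[0,T]$.
Constants $c,C$ may depend on $T$, $\rho$, $(D_m)$ and $\sup_N\theta_N$, and on any masses, exponents and test functions held fixed, but never on $N$.

\section{Solutions of the limit equation}\label{SOL}
In this section $K$ is any symmetric kernel such that
\begin{equation}\label{KB}
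0\le K(j,k)\le Cj^{2/3}k^{-1/2},\qquad j\ge k.
\end{equation}
This holds for $K_0$, and we will see that $K_\theta\le K_0$.
A \emph{solution} to \eqref{CD} is a sequence of non-negative functions $f_m\in C([0,T],L^1(\R^3))$, with $Q_m^\pm(f)\in L^1([0,T]\times\R^3)$, such that $\sum_mm\|f_m(t)\|_1\le1$ and
\begin{equation}\label{MI}
f_m(t)=1_{m=1}P_{D_1t}\rho+\int_0^tP_{D_m(t-s)}(Q_m^+-Q_m^-)(f(s))ds,\qquad t\le T.
\end{equation}
For the truncated kernel $K^n(j,k)=K(j,k)1_{j+k\le n}$, equation \eqref{CD} is a finite system.
It has a bounded non-negative solution $g^n$, with $g^n_m=0$ for $m>n$, which conserves mass and can be continued as long as it stays bounded.

\begin{proposition}\label{P1}
The solution $g^n$ exists for all time. For each $a\ge1$ there is a constant $C$, independent of $n$ and $m$, such that for $t\le T$
$$
\sum_mm^a\|g^n_m(t)\|_1\le C,\qquad \|g_m^n(t)\|_\infty\le Cm^{-a}.
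$$
\end{proposition}

\begin{proof}
Write $g=g^n$. Following \cite{N14}, consider
$$
w_m(t,x)=mD_m^{3/2}p(D_mt,x)=m(4\pi t)^{-3/2}e^{-|x|^2/4D_mt}.
$$
Since $w_m/m$ is non-increasing in $m$, we have $w_{j+k}\le w_j+w_k$. By \eqref{MI},
\begin{align*}
\sum_mmD_m^{3/2}&g_m(t,x)=D_1^{3/2}P_{D_1t}\rho(x)\\
&+\frac12\int_0^t\!\int\sum_{j,k}(w_{j+k}-w_j-w_k)(t-s,x-y)K^n(j,k)(g_jg_k)(s,y)dyds.
\end{align*}
The last term is non-positive, and $mD_m^{3/2}\ge c$ by \eqref{A}. So $g$ is global and
\begin{equation}\label{NB}
\sum_mg_m\le C.
\end{equation}

Set $U=(4\pi|x|)^{-1}*\sum_kkg_k$ and $U_*=\|U(0)\|_\infty$. Then
$$
\partial_tU=-\sum_kkD_kg_k,\qquad \Delta U=-\sum_kkg_k,
$$
so $0\le U\le U_*$.
The system is finite and its reaction terms are bounded in $L^1\cap L^\infty$, so parabolic regularity justifies the calculation
\begin{align*}
\frac d{dt}\int(U_*+U)\sum_jj^ag_j={}&-\int\sum_{j,k}j^ak(D_j+D_k)g_jg_k\\
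&+\frac12\int(U_*+U)\sum_{j,k}\{(j+k)^a-j^a-k^a\}K^n(j,k)g_jg_k.
\end{align*}
For $j\ge k$, by \eqref{A} and \eqref{KB},
$$
\{(j+k)^a-j^a-k^a\}K(j,k)\le Cj^{a-1/3}k^{1/2}\le Cj^{-1/6}\cdot j^akD_k.
$$
Hence the terms with $j\vee k$ larger than some $j_0$, independent of $n$, are absorbed by the negative term.
The others contribute at most $C\int(\sum_jg_j)^2\le C$, by \eqref{NB} and conservation of mass.
This proves the first estimate.

By \eqref{NB} and Cauchy--Schwarz, $\|\sum_jj^ag_j\|_2^2\le C\sum_jj^{2a}\|g_j\|_1\le C$.
The gain term for mass $m$ is at most $Cm^{1-a}(\sum_jj^ag_j)(\sum_kg_k)$, so its $L^2$-norm is at most $Cm^{1-a}$.
Drop the loss term in \eqref{MI} to get, for $m\ge2$,
$$
\|g_m(t)\|_\infty\le Cm^{1-a}\int_0^t(D_m(t-s))^{-3/4}ds\le Cm^{3/2-a}.
$$
Since $a$ is arbitrary, the second estimate follows.
\end{proof}

\begin{proposition}\label{P2}
Equation \eqref{CD} has exactly one solution $f$, and $\sum_mm\|f_m(t)\|_1=1$ for all $t$.
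\end{proposition}

\begin{proof}
Let $n\le n'\le\infty$, and let $f$ be any solution for the kernel $K'=K^{n'}$, where $K^\infty=K$.
Write $g=g^n$ and $\eta_m=g_m-f_m$. We have
$$
g_jg_k-f_jf_k\le\eta_j^+g_k+g_j\eta_k^+,
$$
and, on the set where $\eta_m>0$,
$$
f_mf_k-g_mg_k=-\eta_mg_k-f_m\eta_k\le-\eta_m^+g_k+g_m\eta_k^-.
$$
By Kato's inequality, $\|\eta_m^+(t)\|_1$ is at most the integral of the difference of the reaction terms over the set where $\eta_m>0$. So
\begin{align*}
\|\eta_m^+(t)\|_1\le\int_0^t\!\int\Big(&\sum_{j+k=m}K'(j,k)\eta_j^+g_k-\eta_m^+\sum_kK'(m,k)g_k\\
&+g_m\sum_kK'(m,k)\eta_k^-+g_m\sum_{k>n-m}K(m,k)g_k\Big),
\end{align*}
where the last term accounts for the change of kernel.
Multiply by $m$ and sum.
The first three terms combine to give $\sum_{j,k}K'(j,k)kg_k|\eta_j|$.
Set $e(t)=\sum_mm\|\eta_m(t)\|_1\le2$.
Since $K(j,k)\le Cjk$, Proposition \ref{P1} gives
$$
\sum_mm\|\eta_m^+(t)\|_1\le C\int_0^te(s)ds+C/n.
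$$
The total mass of $f$ does not exceed that of $g$, so the left side is at least $e(t)/2$.
By Gronwall's lemma, $e(t)\le C/n$.

On taking $f=g^{n'}$, we see that $(g^n)$ is a Cauchy sequence.
Its limit has mass $1$ and, by the bounds of Proposition \ref{P1}, it solves \eqref{CD}.
On taking $n'=\infty$, we see that every solution equals this limit.
\end{proof}

\section{Collisions of two free particles}\label{TWO}
Let $z:[s,t]\to\R^3$ be a $C^1$ path and let $S$ be the union of the balls $\bar B(z(u),R)$.
Write $u(y)$ for the first time at which $y\in S$ is covered.
Let $F$ be the set of $(u,\omega)\in(s,t]\times\mathbb S^2$ such that $z(u)+R\omega$ is not covered before time $u$.
The map $(u,\omega)\mapsto z(u)+R\omega$ is a bijection from $F$ to $S\setminus\bar B(z(s),R)$, and $\dot z(u)\cdot\omega\ge0$ on $F$.
By the area formula, for measurable $\chi\ge0$,
\begin{equation}\label{SW}
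\int_{S\setminus\bar B(z(s),R)}\chi(u(y))dy=R^2\int_F\chi(u)(\dot z(u)\cdot\omega)_+d\omega du\le\pi R^2\int_s^t\chi(u)|\dot z(u)|du.
\end{equation}

Fix masses $j,k$, write $\kappa=\kappa_{jk}$, and restrict $R$ to a bounded interval.
Set $W=(V,V')$, and write $\E_w$ for expectation given $W_0=w$.
Two free particles at scale $1$, with $X_0-X_0'=y$, come within distance $R$ during $[s,t]$ exactly when $y\in S_R[s,t]$.
Set $\bar u=\E|V-V'|=(8/\pi)^{1/2}(1/j+1/k)^{1/2}$.
By \eqref{SW}, $\kappa(R)\le\pi R^2\bar u$, so $K_\theta\le K_0$.

\begin{proposition}\label{P3}
For all integers $n,L\ge1$,
\begin{gather}
\E_w|S_R[0,1]\cap S_R[n,n+1]|\le CR^2(1+|w|)^2n^{-3/2},\label{DH}\\
0\le L^{-1}\E|S_R[0,L]|-\kappa(R)\le CR^2L^{-1/2}.\label{KL}
\end{gather}
Moreover $R^{-2}\E|S_R[0,L]|\to\pi\bar uL$ as $R\to0$.
\end{proposition}

\begin{proof}
By \eqref{SW}, $|S_R[s,s+1]|\le CR^2(1+\int_s^{s+1}|W_u|du)$.
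Also $\E_w|W_u|^2\le C(1+|w|^2)$ for all $u$.
This gives \eqref{DH} for $n=1$.
For $n\ge2$, condition on $W_n$ and on the past up to time $1$.
Then $Z_n$ is Gaussian with covariance at least $cnI$.
Indeed, in \eqref{Y}, conditioning on $V_t$ reduces the variance of $Y_t$ by a bounded amount, and leaves it positive for $t>0$.
Under the same conditioning, $S_R[n,n+1]-Z_n$ is independent of $Z_n$.
So, given the past up to time $1$, any point lies in $S_R[n,n+1]$ with probability at most $Cn^{-3/2}(1+|W_1|)$.
Integrate over $S_R[0,1]$ to obtain \eqref{DH}.

The lower bound in \eqref{KL} holds by subadditivity.
For the upper bound, divide a long interval into blocks of length $L$, and each block into unit intervals.
By \eqref{DH}, the overlaps of the sausage of one block with those of later blocks have total expected volume at most
\begin{equation}\label{BO}
CR^2\sum_{n\ge1}(n\wedge L)n^{-3/2}\le CR^2L^{1/2}.
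\end{equation}
Now apply Bonferroni's inequality.

In the last assertion, the upper bound follows from \eqref{SW}.
For fixed $u>0$, almost surely $Z_{u'}\ne Z_u$ for all $u'<u$.
To see this, cover $[0,u-\delta]$ by $O(n)$ intervals of length $1/n$, and note that $Z$ is Lipschitz while $Z_u-Z_{u'}$ has a bounded density on $\R^3$.
Suppose that $\dot Z_u\cdot\omega>0$.
For $u'<u$ close to $u$, we have $|Z_u+R\omega-Z_{u'}|\ge R+(Z_u-Z_{u'})\cdot\omega>R$ for all $R$.
For the remaining $u'$, we have $|Z_u-Z_{u'}|>2R$ once $R$ is small.
So $(u,\omega)\in F$ for all small $R$, and the lower bound follows from \eqref{SW} by Fatou's lemma.
\end{proof}

Set $q(u,x)=p((D_j+D_k)u,x)$ and fix $0<\delta<h$.
Write $H_N$ for the probability that two independent free particles at scale $\ell$, started from $(x,v)$ and $(x',v')$, are within distance $\ve(r_j+r_k)$ at some time in $[\delta,h]$.

\begin{proposition}\label{P4}
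Uniformly in $x,x'\in\R^3$ and $|v|,|v'|\le\ell^{-1/2}$,
$$
NH_N\to K_\theta(j,k)\int_\delta^hq(u,x-x')du.
$$
\end{proposition}

\begin{proof}
For $u\in[\delta,2h]$, the vector $(X_u-X'_u,V_u,V'_u)$ is Gaussian.
By \eqref{L} and \eqref{Y}, its mean is $(x-x',0,0)+o(1)$ and its covariance is
$$
\operatorname{diag}\big(2(D_j+D_k)uI,\ I/j,\ I/k\big)+o(1),
$$
uniformly. So, for large $N$, its density $\nu_u$ satisfies $\nu_u(y,w)\le Ce^{-c|w|^2}$ and
$$
|\nu_u(y,w)-q(u,x-x')(M_j\otimes M_k)(w)|\le C(o(1)+|y|)e^{-c|w|^2}.
$$
Fix an integer $L$ and set $R=\theta_N(r_j+r_k)$.
By scaling, the probability of contact during $[u,u+L\ell^2]$ is
$$
\int dw\,\E_w\int_{\ell S_R[0,L]}\nu_u(y,w)dy=\ell^3\big\{q(u,x-x')\E|S_R[0,L]|+o(\theta_N^2)\big\}.
$$
Here we used \eqref{SW} to bound the volume and $|y|\le\ell(R+\sup_{[0,L]}|Z|)$.

Divide $[\delta,h]$ into blocks of length $L\ell^2$.
A final incomplete block contributes $o(1/N)$.
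By the bound on $\nu_u$, \eqref{DH} and \eqref{BO}, the probabilities of contact both in a given block and in a later one sum to at most $C\ell^3R^2L^{1/2}$.
There are $O(L^{-1}\ell^{-2})$ blocks and $N\ell=\theta_N^{-2}$, so Bonferroni's inequality gives
$$
\Big|NH_N-\frac{\E|S_R[0,L]|}{\theta_N^2L}\int_\delta^hq(u,x-x')du\Big|\le CL^{-1/2}+o(1).
$$
If $\theta=0$, the fraction converges to $K_0(j,k)$ by Proposition \ref{P3}.
If $\theta>0$, it converges because $|S_R[0,L]|$ is continuous in $R$, and by \eqref{KL} the limit is within $CL^{-1/2}$ of $K_\theta(j,k)$.
Now let $L\to\infty$.
\end{proof}

\section{Estimates for the particle system}\label{GH}
Write $\cT_m$ for the set of binary trees whose $m$ leaves carry distinct elements of $\{1,\dots,N\}$, so that $|\cT_m|\le CN^m$.
Write $A(\tau)$ for the set of leaves of $\tau$.
To each tree we attach a \emph{ghost}, with a birth time $b_\tau\le\infty$ and a path $(\xi_\tau(t))_{t\ge b_\tau}$.
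The ghost of a leaf is born at time $0$, in the initial state of that particle.
If $\tau$ has subtrees $\sigma,\sigma'$, then $b_\tau$ is the first time $t\ge b_\sigma\vee b_{\sigma'}$ at which the balls of their ghosts meet, and $\xi_\tau(b_\tau)$ is given by the merging rule.
After birth, a ghost moves freely for ever, driven by $B^{A(\tau)}$.

By induction, a real particle with merger tree $\tau$ is born at $b_\tau$ and follows this ghost throughout its life.
Ghosts with disjoint sets of leaves are independent.
Distinct real particles have disjoint labels if they have equal mass or are present together.

\begin{proposition}\label{P5}
Let $\tau\in\cT_m$ and $t\le T$.
The law of $\xi_\tau(t)$ on $\{b_\tau\le t\}$ is at most $CN^{1-m}\lambda_m$.
If $\tau$ has subtrees $\sigma,\sigma'$, then the law of $(b_\tau,\xi_\tau(b_\tau))$ on $\{b_\tau\le T\}$ is at most
\begin{equation}\label{BL}
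CN^{1-m}(dt+\ell\ve\,\delta_0)\otimes\lambda_m.
\end{equation}
Moreover, for $I=(s,s+h]\subseteq[0,T]$ and any Borel set $\Lambda\subseteq\R^3$,
\begin{equation}\label{TB}
\mathbb P\big(b_\sigma\vee b_{\sigma'}\in I,\ b_\tau\in I,\ X_\tau(b_\tau)\in\Lambda\big)\le CN^{1-m}h(h+\ell\ve)|\Lambda|.
\end{equation}
\end{proposition}

\begin{proof}
For a leaf, the birth law is at most $C\delta_0\otimes\lambda_1$.
For any tree, the first assertion follows from the bound on the birth law, since $\lambda_m$ is invariant and $B^{A(\tau)}$ is independent of the birth data.
Suppose the bounds hold for $\sigma$ and $\sigma'$, which have masses $j$ and $k$.
By independence, the joint law of $b_\sigma\vee b_{\sigma'}$ and the two states at that time is at most
\begin{equation}\label{JL}
CN^{2-m}(du+\delta_0)\otimes\lambda_j\otimes\lambda_k.
\end{equation}
Afterwards the two ghosts move freely and independently.

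Consider then two free particles started at time $u$ from $\lambda_j\otimes\lambda_k$.
Their centre of mass and their separation have Lebesgue distribution, independently of the stationary velocities.
At each time $t$, the average $(jV_t+kV'_t)/m$ has density $M_m$ and is independent of $V_t-V'_t$.
Integrate over the centre of mass, and then over the separation, using \eqref{SW} with $R=\ve(r_j+r_k)$.
Since $\ve^2/\ell=1/N$, the time of first contact and the merged state have law at most
$$
C(\ve^3\delta_u+N^{-1}1_{t>u}dt)\otimes\lambda_m.
$$
On integrating over $u$ against \eqref{JL}, we get \eqref{BL} and \eqref{TB}.
\end{proof}

These constants depend on $m$, so large particles need a different argument.
For a set $A$ of initial particles, the \emph{reduced system} is the one obtained by deleting them.
It is independent of the ghosts with leaves in $A$.
Say that a merger \emph{crosses} $A$ if it joins a label contained in $A$ to a label disjoint from $A$.
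Until the first such merger, the particles outside $A$ merge exactly as in the reduced system, because the ordering of pairs is fixed.
So the outside partner in the first crossing merger is a particle of the reduced system, at the same position and within its lifetime.

For the full system or a reduced one, and for an integer $J\ge0$, set
$$
\Xi_J(t)=\frac1N\sum_{\alpha\text{ present at }t,\ m_\alpha>J}m_\alpha^{2/3}(1+|V_\alpha(t)|).
$$

\begin{proposition}\label{P6}
Uniformly in $A$ and $J$,
\begin{equation}\label{XI}
\E\int_0^T\Xi_J(t)dt\le C(1+J)^{-1/6}.
\end{equation}
For each fixed $m$, and for $t\le T$,
\begin{equation}\label{VE}
\E\sum_{\alpha:\,m_\alpha=m,\ b_\alpha\le t}\big(|V_\alpha(b_\alpha)|^6+|V_\alpha(e_\alpha\wedge t)|^6\big)\le CN\ell^{-2}.
\end{equation}
\end{proposition}

\begin{proof}
By It\^o's formula and \eqref{A}, the drift of $m|V|^6$ for a free particle is
$$
\ell^{-2}D_m^{-1}(42|V|^4/m-6|V|^6)\le\ell^{-2}(C-c|V|^6),
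$$
with constants independent of $m$.
By convexity, a merger does not increase $\sum_\alpha m_\alpha|V_\alpha|^6$.
Summing over the particles present gives $\E\int_0^T\sum_\alpha|V_\alpha|^6dt\le CN$.
Then \eqref{XI} follows from the inequality
$$
m^{2/3}(1+|v|)\le2m^{-1/6}(m+|v|^6).
$$
Write $x_m$ and $y_m$ for the contributions of the first and second terms to the left side of \eqref{VE}, multiplied by $m$.
The drift bound gives $y_m\le x_m+CN\ell^{-2}$.
Also $x_1\le CN$ and, by convexity, $x_m\le y_1+\dots+y_{m-1}$ for $m\ge2$.
So \eqref{VE} follows by induction.
\end{proof}

\begin{proposition}\label{P7}
Fix a mass $j$ and a continuous function $v:[s,t]\to\R^3$.
Let $\cW_J$ be the set of $x$ such that the ball with radius $\ve r_j$ and centre $x+\ell^{-1}\int_s^uv$ meets, at some time $u\in[s,t]$, a particle of the reduced system of mass greater than $J$.
Then, with $C$ depending only on $j$, and for $N\ge2$,
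$$
|\cW_J|\le C\int_s^t(1+|v(u)|)\Xi_J(u)du+C\ell\ve(J+\log N).
$$
\end{proposition}

\begin{proof}
The set $\cW_J$ is a union of sausages, one for each particle $\alpha$ concerned, of radius $\ve(r_j+r_{m_\alpha})$.
By \eqref{SW}, the first term bounds their volumes, apart from their starting balls.
The particles present just before time $s$ (the initial particles, if $s=0$) have starting balls of total volume at most $CN\ve^3$.

Any other particle is born during $[s,t]$, with mass $m=m_1+m_2$ say, where $m_1\ge m_2$.
If $m_1\le J$, its starting ball has volume at most $C\ve^3J$, and there are fewer than $N$ mergers.
If $m_1>J$, the final ball of the heavier parent has been counted already.
The merger moves the centre of this ball by at most $2\ve r_mm_2/m$, and increases its radius by at most $\ve r_mm_2/m$.
So the new volume is at most $C\ve^3m_2$.
Each initial particle belongs to the lighter parent at most $\log_2N$ times, so the sum of $m_2$ over all mergers is at most $N\log_2N$.
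Finally, recall that $N\ve^3=\ell\ve$.
\end{proof}

\section{Related work}\label{RW}
Smoluchowski \cite{S} obtained the kernel $4\pi(D_j+D_k)(r_j+r_k)$ by considering Brownian spheres.
Lang and Nguyen \cite{LN} made this rigorous when radius and diffusivity do not depend on mass, and Sznitman \cite{Sz} treated annihilating spheres.
Hammond and Rezakhanlou \cite{HR1} allowed mass-dependent diffusivities, with a random short-range interaction, and indicated extensions to hard cores and to mass-dependent ranges.
See \cite{YRH} for continuous masses, \cite{N04} for an outline in the case of Einstein's diffusivity, and \cite{H} for a survey.
The free motion in all these works is Brownian.

For particles with inertia, the physical theory is set out by Fuchs \cite{F}.
Gopalakrishnan and Hogan \cite{GH} estimated the transition kernel from simulations of the Langevin equation.
Norris \cite{N06} discussed collisions of a single pair of Ornstein--Uhlenbeck particles, and the resulting change of kernel.
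Many-particle systems with inertia are considered in \cite{FHP,CFX}, where pairs coalesce at a prescribed random rate.
We know of no previous derivation of \eqref{CD} from Langevin particles merging on contact, in either of the regimes \eqref{SC}.

Several of our tools have earlier sources.
The subadditive Gaussian weight is taken from \cite{N14}, and a pointwise bound of the same kind appears in \cite{HR2}.
The use of the Newtonian potential to control moments is also from \cite{HR2}, and we make no claim of novelty for the existence part of Proposition \ref{P2}.
What we need is uniqueness among all solutions of finite mass.
Our proof is an integrated form of the one-sided comparison in \cite{N14}, using a weighted norm as in Ball and Carr \cite{BC}.
The theorem of \cite{N14} cannot simply be quoted: when $D_m=m^{-2/3}$, its hypotheses require the kernel to be bounded on $\N^2$.
Bounding correlations by collision trees is a standard device, as in \cite{LN}, and so is the comparison with a system from which some particles are removed.
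The definition of $\kappa$ is modelled on the Wiener sausage \cite{Sp}.

\section{Convergence}\label{CV}
Define measures on $[0,T]\times\R^3$ by
$$
\Gamma_{jk}^N=\frac1N\sum\delta_{(t,x)},
$$
where the sum is over ordered pairs of particles, of masses $j$ and $k$, which merge at a time $t\le T$, and $x$ is the position of the new particle.
Each particle merges at most once, so $\sum_k\Gamma^N_{jk}$ has total mass at most $1$.

\begin{theorem}\label{T1}
Assume \eqref{A} and \eqref{SC}, and let $\rho$ be a bounded probability density on $\R^3$.
Then equation \eqref{CD}, with the kernel $K_\theta$ of \eqref{K}, has a unique solution $f$, which is global and conserves mass.
For all $t\ge0$ and all bounded continuous functions $\psi$ on $\R^3\times\N$,
$$
\sum_mm\int\psi(x,m)\mu^N_{m,t}(dx)\to\sum_mm\int\psi(x,m)f_m(t,x)dx
$$
in probability.
Moreover $\Gamma^N_{jk}\to K_\theta(j,k)f_jf_k\,dtdx$ vaguely, in probability, for all $j,k$ and $T$.
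\end{theorem}

We state two lemmas, deduce the theorem, and then prove the lemmas.
The first expresses the empirical measures in terms of the mergers.

\begin{lemma}\label{L1}
Fix $m$, $t\le T$ and $\psi\in C_c^\infty(\R^3)$, and set $\Phi(u,x)=1_{u\le t}P_{D_m(t-u)}\psi(x)$.
Then, with $C$ independent of $J$,
\begin{multline*}
\limsup_{N\to\infty}\E\Big|\mu^N_{m,t}(\psi)-1_{m=1}\int\Phi(0,x)\rho(x)dx\\
-\frac12\sum_{j+k=m}\Gamma^N_{jk}(\Phi)+\sum_{k\le J}\Gamma^N_{mk}(\Phi)\Big|\le C(1+J)^{-1/6}.
\end{multline*}
\end{lemma}

The second expresses the mergers in terms of the empirical measures.
Fix $j,k$ and $\phi\in C^1_c([0,T]\times\R^3)$.
For $h=T/n\le1/2$, with $n\in\N$, set
$$
\Psi_h(\mu)=K_\theta(j,k)\sum_{s\in\{0,h,\dots,T-h\}}\int_{h^2}^h\!\iint\phi(s,x)q(u,x-x')\mu_{j,s}(dx)\mu_{k,s}(dx')du.
$$

\begin{lemma}\label{L2}
With $C$ independent of $h$,
$$
\limsup_{N\to\infty}\E|\Gamma^N_{jk}(\phi)-\Psi_h(\mu^N)|\le Ch^{1/2}.
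$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T1}]
The first assertion is Proposition \ref{P2}, as $T$ is arbitrary.
Let $\mathbb D$ be the set of rational multiples of $T$ in $[0,T]$.
The measures $\Gamma^N_{jk}$ and $\mu^N_{m,t}$, for $t\in\mathbb D$, have mass at most $1$.
So, along a subsequence of any given subsequence, they converge jointly in law, for the vague topology, to limits $\Gamma_{jk}$ and $\mu_{m,t}$.

Let $\phi\ge0$ be continuous with compact support, and let $a\in\N$.
Expand $\Gamma^N_{jk}(\phi)^a$ as a sum over $a$-tuples of real particles of mass $j+k$.
Tuples with a repetition contribute $O(1/N)$.
In the others the labels are disjoint, so the ghosts are independent.
By \eqref{BL}, $\E\Gamma_{jk}(\phi)^a\le(C\iint\phi)^a$, with $C$ independent of $a$ and $\phi$.
On letting $a\to\infty$, we see that $\Gamma_{jk}$ almost surely has a density bounded by $C$.
Also, $\sum_k\Gamma_{mk}$ has an integrable density.

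Define $\tilde f_m$ by the right side of \eqref{MI}, with $Q_m^+$ replaced by $\frac12\sum_{j+k=m}\Gamma_{jk}$ and $Q_m^-$ by $\sum_k\Gamma_{mk}$.
Then $\tilde f_m\in C([0,T],L^1)$ and $\tilde f_m$ is bounded above.
The function $\Phi$ in Lemma \ref{L1} vanishes at spatial infinity, and its discontinuities form a null set for each $\Gamma_{jk}$.
So we can let $N\to\infty$ and then $J\to\infty$, to get $\mu_{m,t}=\tilde f_m(t,x)dx$ for $t\in\mathbb D$.
By continuity and Fatou's lemma, $\tilde f_m\ge0$ and $\sum_mm\|\tilde f_m(t)\|_1\le1$ for all $t\le T$.

The functional $\Psi_h$ is vaguely continuous on measures of mass at most $1$.
So Lemma \ref{L2} gives $\E|\Gamma_{jk}(\phi)-\Psi_h(\mu)|\le Ch^{1/2}$.
The set $\{\tilde f_k(t):t\le T\}$ is compact in $L^1$, so $q(u,\cdot)*\tilde f_k(t)\to\tilde f_k(t)$ in $L^1$ as $u\to0$, uniformly in $t$.
Since $\tilde f_j$ and $\tilde f_k$ are bounded, and continuous in $L^1$, it follows that almost surely
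$$
\Psi_h(\mu)\to K_\theta(j,k)\iint\phi\tilde f_j\tilde f_k\,dxdt\quad\text{as }h\to0.
$$
Hence $\Gamma_{jk}=K_\theta(j,k)\tilde f_j\tilde f_k\,dtdx$, so $\tilde f$ is a solution to \eqref{CD}.
By Proposition \ref{P2}, $\tilde f=f$.

The limit is deterministic and does not depend on the subsequence, so we have vague convergence in probability.
Any given time belongs to $\mathbb D$ for a suitable $T$.
Finally, $m\mu^N_{m,t}(dx)$ and $mf_m(t,x)dx$ are probability measures on $\R^3\times\N$, so vague convergence implies weak convergence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L1}]
For each particle $\alpha$ of mass $m$, the process $\Phi(u,Y_\alpha(u))$ is a martingale during its lifetime, up to time $t$.
There are at most $N$ such particles, their martingales are orthogonal, and $\nabla\Phi$ is bounded.
So
$$
\frac1N\sum_{\alpha:\,m_\alpha=m,\ b_\alpha\le t}\big\{\Phi(e_\alpha\wedge t,Y_\alpha(e_\alpha\wedge t))-\Phi(b_\alpha,Y_\alpha(b_\alpha))\big\}
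$$
has second moment at most $C/N$.
By \eqref{VE} and H\"older's inequality, replacing $Y$ by $X$ makes an error $O(\ell^{2/3})$ in $L^1$.
A particle which merges is within $2\ve N^{1/3}$ of the new particle.
So, using the law of large numbers for the initial term when $m=1$, the expression in the lemma tends to $0$ in $L^1$ if we sum over all $k$.

It remains to bound the mass of $\sum_{k>J}\Gamma^N_{mk}$.
Suppose that a particle with tree $\sigma\in\cT_m$ merges with one of mass greater than $J$.
This is the first merger to cross $A(\sigma)$.
So the ghost of $\sigma$ meets a particle of mass greater than $J$ in the reduced system, which is independent of it.
The birth law of the ghost is at most $CN^{1-m}(du+\delta_0)\otimes\lambda_m$.
Condition on its birth time, on its velocity path and on the reduced system, and integrate over its birth position.
By Proposition \ref{P7} and \eqref{XI}, the probability is at most
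$$
CN^{1-m}\big\{(1+J)^{-1/6}+\ell\ve(J+\log N)\big\}.
$$
Sum over $\sigma$, divide by $N$, and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}]
Here $o(1)$ refers to $N\to\infty$ with $h$ fixed, and errors are measured in $L^1$.
Choose a ball $\Lambda$ with $\phi$ supported in $[0,T]\times\Lambda$.
By \eqref{BL}, mergers at time $0$ contribute $o(1)$.
Consider one interval $I=(s,s+h]$.
Write $\cP$ for the set of ordered pairs $(\sigma,\sigma')$ of trees of distinct particles present at time $s$, with masses $j,k$.
Write $\tau$ for the tree with subtrees $\sigma,\sigma'$.
For pairs in $\cP$, the time $b_\tau$ is the first contact of the two ghosts after $s$.

We will use the following consequence of Proposition \ref{P5}.
Let $\Theta\ge0$ be a function of $i$ paths after time $s$.
Summing over $i$-tuples of distinct particles present at time $s$, with given masses, and applying $\Theta$ to their ghosts, we have
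\begin{equation}\label{DOM}
\E\sum\Theta\le CN^i\int\mathbf E\Theta\,dx_1\cdots dx_i.
\end{equation}
Under $\mathbf E$, the paths are independent free particles with stationary velocities, started at time $s$ from $x_1,\dots,x_i$.
For two such particles, write $\Sigma_u$ for the set of values of $x_1-x_2$ which lead to contact during $[s,s+u]$.
It depends only on the velocity paths and, by \eqref{SW},
\begin{equation}\label{SI}
N(\mathbf E|\Sigma_u|^2)^{1/2}\le C(u+\ell\ve).
\end{equation}

\emph{Step 1.}
We replace $\Gamma^N_{jk}(\phi1_I)$ by
$$
\frac1N\sum_{\cP}\phi(b_\tau,X_\tau(b_\tau))1_{b_\tau\in I}.
$$
This omits the mergers in which a partner is born during $I$.
By \eqref{TB}, these contribute at most $Ch^2+o(1)$.
It also adds the pairs in $\cP$ with $b_\tau\in I$ which do not really merge with each other.
For such a pair, the first merger to cross $A(\tau)$ occurs in $I$.
So one of the two ghosts meets, during $I$, a particle of the reduced system.

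Fix $\sigma,\sigma'$, and let $\cW_0,\cW_0'$ be the sets of Proposition \ref{P7} for the two velocity paths on $[s,s+h]$.
The set of starting points $(x_1,x_2)$ concerned has measure at most $|\Sigma_h|(|\cW_0|+|\cW_0'|)$.
The reduced system is independent of the ghosts.
So, by Propositions \ref{P5} and \ref{P7}, \eqref{SI} and Cauchy--Schwarz, the probability is at most
$$
CN^{1-j-k}(h+\ell\ve)\Big(\int_I\E\,\Xi_0(u)du+\ell\ve\log N\Big).
$$
Sum first over the intervals $I$, using \eqref{XI}, and then over $\sigma,\sigma'$.
The total error in this step, for all the intervals together, is at most $Ch+o(1)$.

\emph{Step 2.}
We replace $\phi(b_\tau,X_\tau(b_\tau))$ by $\phi(s,X_\sigma(s))$.
Set
$$
\Delta_I=\sup_{u\in I}|X_\sigma(u)-X_\sigma(s)|+\ve(r_j+r_k).
$$
Under $\mathbf E$, the displacement is a centred Gaussian process with $\mathbf E|X_u-X_{u'}|^2\le6D_j|u-u'|$.
By Kolmogorov's criterion, $(\mathbf E\Delta_I^a)^{1/a}\le C(h^{1/2}+\ve)$ for each $a\ge1$.
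Since $\phi$ is Lipschitz and compactly supported, \eqref{DOM} and \eqref{SI} bound the error by
$$
CN\,\mathbf E\big(|\Sigma_h|(h+\Delta_I)(1+\Delta_I)^3\big)\le Ch^{3/2}+o(1).
$$

\emph{Step 3.}
We replace $1_{b_\tau\in I}$ by the indicator $\chi_{\sigma\sigma'}$ that the two ghosts are in contact at some time in $[s+h^2,s+h]$.
The two indicators differ only if there is contact during $[s,s+h^2]$.
By \eqref{DOM} and \eqref{SI}, the error is at most $Ch^2+o(1)$.
Next, we restrict to the set $\cP'$ of pairs in which both speeds at time $s$ are at most $\ell^{-1/2}$.
By the same bounds and Cauchy--Schwarz, this costs $o(1)$.
We have arrived at
$$
G=\frac1N\sum_{\cP'}\phi(s,X_\sigma(s))\chi_{\sigma\sigma'}.
$$

\emph{Step 4.}
Let $\cF_s$ be generated by the initial states and all the Brownian motions up to time $s$.
Given $\cF_s$, the ghosts of the particles present continue as independent free particles.
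So two terms in $G$ are conditionally independent unless they share a particle.
Apply \eqref{DOM} with $i=2$ and $i=3$.
In each case one particle starts in $\Lambda$, and by \eqref{SI} each of the others gives a factor $O(1/N)$.
Hence
$$
\E\operatorname{Var}(G\mid\cF_s)\le CN^{-2}(N^2\cdot N^{-1}+N^3\cdot N^{-2})\le C/N.
$$

\emph{Step 5.}
There are at most $N^2$ pairs, so Proposition \ref{P4}, with $\delta=h^2$, gives
$$
\E(G\mid\cF_s)=\frac{K_\theta(j,k)}{N^2}\sum_{\cP'}\phi(s,X_\sigma(s))\int_{h^2}^hq(u,X_\sigma(s)-X_{\sigma'}(s))du+o(1).
$$
The summand is a bounded integrable function of the two positions.
So, by \eqref{DOM}, restoring the pairs in $\cP\setminus\cP'$ costs $o(1)$.
Adding the diagonal terms, when $j=k$, costs $o(1)$ also.
The result is the term of $\Psi_h(\mu^N)$ indexed by $s$.
There are $T/h$ intervals, so the errors add up to at most $Ch^{1/2}+o(1)$.
\end{proof}

\section{Coagulation of aerosols}\label{APP}
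For a sphere much smaller than the mean free path of the gas, Epstein \cite{E} found a drag proportional to surface area.
In suitable units this gives $D_m=m^{-2/3}$, which satisfies \eqref{A}.
On taking $\theta=0$ in Theorem \ref{T1}, we obtain the free-molecular coagulation-diffusion equation, in which
$$
D_m=m^{-2/3},\qquad K(j,k)=\sqrt{8\pi}\,(j^{1/3}+k^{1/3})^2(j^{-1}+k^{-1})^{1/2}.
$$
No relation between $\ell$ and $\ve$ is needed beyond \eqref{SC}, so the persistence length may exceed the distance between neighbouring particles.

Condition \eqref{A} holds also for Stokes drag, $D_m=m^{-1/3}$, and for the slip-corrected laws $D_m=m^{-1/3}+c\,m^{-2/3}$.
For $\theta>0$, the theorem then gives the kernel in the transition regime.
We check that this family joins the two classical formulas.

\begin{proposition}\label{P8}
For all $j,k$ we have $K_\theta(j,k)>0$ for all $\theta$, and
$$
\lim_{\theta\to0}K_\theta(j,k)=K_0(j,k),\qquad
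\lim_{\theta\to\infty}\theta K_\theta(j,k)=4\pi(D_j+D_k)(r_j+r_k).
$$
\end{proposition}

\begin{proof}
In \eqref{KL}, divide by $R^2$, let $R\to0$, and then let $L\to\infty$.
By the last part of Proposition \ref{P3}, $\kappa(R)/R^2\to\pi\bar u$, which is the first limit.
Since $\kappa$ is non-decreasing, it is positive.

By \eqref{Y}, $Z_t=\beta_t+\zeta_t-\zeta_0$, where $\beta$ is a Brownian motion with generator $(D_j+D_k)\Delta$ and $\zeta=V/\gamma_j-V'/\gamma_k$ is stationary.
Set $\beta^R_t=\beta_{R^2t}/R$ and $\zeta^R_t=\zeta_{R^2t}/R$.
Then $\kappa(R)/R$ is the growth rate of the expected volume of the sausage of radius $1$ around $\beta^R+\zeta^R$.
For $a>2$ and $R\ge1$, we have $\E\sup_{[0,1]}|\zeta^R|^a\le CR^{2-a}$.

Fix $\delta\in(0,1)$.
On a unit time interval where $|\zeta^R|\le\delta$, this sausage lies between those of $\beta^R$ with radii $1-\delta$ and $1+\delta$.
The volumes of all three sausages over a unit interval are bounded in $L^2$.
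So, by Cauchy--Schwarz and stationarity, the other unit intervals contribute $o(1)$ to each growth rate as $R\to\infty$.
The sausage of $\beta^R$ with radius $r$ has growth rate $4\pi(D_j+D_k)r$, by \cite{Sp}.
Let $R\to\infty$ and then $\delta\to0$ to obtain $\kappa(R)/R\to4\pi(D_j+D_k)$, which is the second limit.
\end{proof}

Fuchs's interpolation formula is an approximation with these same two limits, and we do not assert that it equals $K_\theta$.
Proposition \ref{P8} concerns only the kernel: the particle limit with $\ve/\ell\to\infty$, in which inertia is negligible, is not covered by Theorem \ref{T1}.

\end{document}
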